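\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ms}{\mathscr}
\newcommand{\G}{\Gamma}
\newcommand{\tH}{\widehat H}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}
\title[Self-dual manifolds of non-negative scalar curvature]
{The topology of self-dual manifolds of non-negative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify compact self-dual 4-manifolds of non-negative scalar curvature
up to finite covers and $s$-cobordism, with no assumption on the fundamental
group or on the twistor space. Such a manifold has a finite cover which is
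either (a) a scalar-flat K\"ahler surface with reversed orientation, or
(b) topologically $s$-cobordant to $m(S^1\times S^3)\#n\CP^2$.
In the case (b), which includes all metrics of positive scalar curvature,
we show that the fundamental group is a free product of finite-by-$\ZZ$
groups and that the equivariant intersection form is standard.
The same conclusions hold under half positive isotropic curvature.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Taubes \cite{Ta} proved that every compact oriented 4-manifold carries a
self-dual metric once sufficiently many copies of $\CP^2$ are added to it.
In particular every finitely presented group is the fundamental group of a
compact twistor space. The twistor spaces accessible to algebraic geometry
are far more special. If a twistor space is Moishezon, the 4-manifold is
homeomorphic to $n\CP^2$ by Campana \cite{C91}, and the conformal class
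contains a metric of positive scalar curvature by Poon \cite{P88}.
This positivity, through Hitchin's vanishing theorem \cite{Hi80}, underlies
classification results such as that of Honda \cite{Ho} on $4\CP^2$.
It is therefore a basic problem to find out which 4-manifolds carry a
self-dual metric of positive, or of non-negative, scalar curvature.

In the simply connected case LeBrun \cite{LB86} solved this problem
topologically: if the scalar curvature is positive, the manifold is
homeomorphic to $n\CP^2$, and if it is zero, the only new possibility is that
the metric is K\"ahler for the opposite orientation.
Infinite fundamental groups do occur, since the manifolds
\[
M_{m,n}:=m(S^1\times S^3)\,\#\,n\CP^2\qquad (M_{0,0}=S^4)
\]
carry self-dual metrics of positive scalar curvature \cite{LB91,Ki}.
Converse statements have needed additional hypotheses.
The conformally flat case is understood by means of Kleinian groups \cite{Iz}
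and of the Ricci flow \cite{CTZ}, and Fujiki \cite{Fu} treated, with one
exceptional case, twistor spaces of positive algebraic dimension.
In this paper we remove such hypotheses.

\begin{theorem}\label{thm:main1}
Let $M$ be a compact connected oriented 4-manifold with a self-dual metric of
non-negative scalar curvature. Then exactly one of the following holds.
\begin{enumerate}
\item[(a)] A finite cover of $M$, with the reversed orientation, is a
scalar-flat K\"ahler surface.
\item[(b)] A finite cover of $M$ is topologically $s$-cobordant, and in
particular homotopy equivalent, to $M_{m,n}$ for some $m,n\ge 0$.
\end{enumerate}
If the scalar curvature is positive at some point, then {\em(b)} holds.
\end{theorem}

The surfaces in (a) are well known: they are birationally ruled, or are
finitely covered by a torus or a K3 surface \cite{Ya}.
In the case (b) we can describe $M$ itself.

\begin{theorem}\label{thm:main2}
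In the case {\em(b)}, put $\G=\pi_1(M)$, $m=b_1(M)$ and $n=b_2(M)$.
\begin{enumerate}
\item[(i)] $\G\simeq(G_1\rtimes\ZZ)*\dots*(G_m\rtimes\ZZ)$, where each $G_i$
is a finite group with periodic cohomology of period dividing four.
\item[(ii)] $\pi_2(M)$ is a free $\ZZ\G$-module of rank $n$, and it has an
orthonormal basis for the equivariant intersection form.
\item[(iii)] If $\G$ is torsion-free, $M$ is topologically $s$-cobordant to
$M_{m,n}$.
\item[(iv)] If $m=0$, $M$ is homeomorphic to $n\CP^2$. If $m=1$, a finite
cover of $M$ is homeomorphic to $M_{1,n'}$ for some $n'$.
\end{enumerate}
\end{theorem}

Thus, in contrast with Taubes' theorem, the torsion-free fundamental groups of
compact self-dual manifolds of positive scalar curvature are exactly the
finitely generated free groups. Self-duality is used only to control one
Weitzenb\"ock formula. So we actually prove Theorem \ref{thm:main2} for a
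larger class of manifolds, which contains those of half positive isotropic
curvature studied by Richard and Seshadri \cite{RS}.

The main step is to show that $\G$ is virtually free.
In Section \ref{s:lap} we invert the Laplacian on anti-self-dual 2-forms on
the universal cover, in $L^1$ rather than in $L^2$. In dimension four this
suffices to project compactly supported 1-forms onto integrable closed ones,
and the projection yields a cocycle of $\G$ in $L^1$ which grows linearly.
In Section \ref{s:vf} we show that a cocycle of this kind is sublinear on every
one-ended subgroup, and apply Dunwoody's accessibility theorem.
In Section \ref{s:form} we diagonalize the equivariant intersection form, and
in Section \ref{s:fin} we analyze the finite subgroups of $\G$.
Section \ref{s:summary} assembles the results and gives a version of the main
step in all dimensions.

Several ingredients have precedents. The decay of heat semigroups on forms over
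universal covers was used by Elworthy, Li and Rosenberg \cite{ELR}.
That $\ell^1$-cohomology in degree one is governed by ends is classical
(see \cite{Go}). The idea of testing an equivariant form by Donaldson's theorem
on finite covers is due to Friedl, Hambleton, Melvin and Teichner \cite{FHMT}.
The method of Section \ref{s:fin} is that of Crisp \cite{Cr};
see also \cite{BBH}.

\vspace{3mm}\noindent
{\bf Notations.}
$M$ is a compact connected oriented Riemannian 4-manifold without boundary,
$X$ is its universal cover, and $\G$ is the deck group.
We write $|g|$ for the word length of $g\in\G$ with respect to a fixed finite
symmetric generating set. The scalar curvature is $s$, and self-dual means
$W^-=0$. The spaces of smooth compactly supported $k$-forms and anti-self-dual
2-forms on $X$ are $\Omega^k_c$ and $\Omega^-_c$, and $d^-$ is the
anti-self-dual part of $d$. All Laplacians are non-negative.
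The $L^p$-norm on $X$ is $\|\cdot\|_p$ and the $L^2$-pairing is
$\langle\,,\rangle$. Tate cohomology is denoted by $\tH^*$.

\section{The Laplacian on anti-self-dual forms}\label{s:lap}
\subsection{A dichotomy}
On anti-self-dual 2-forms the Hodge Laplacian satisfies
\begin{align}\label{W}
\Delta=2d^-d^*=\nabla^*\nabla+\ms R,\qquad \ms R:=\frac s3-2W^-.
\end{align}

\begin{definition}{\em
We say that $M$ is of {\em definite type} if $\ms R\ge0$ everywhere and
$X$ has no non-zero parallel anti-self-dual 2-form.}
\end{definition}

This property is inherited by finite covers. A parallel form is harmonic, so
it is annihilated by $\ms R$. Hence $M$ is of definite type if $\ms R\ge 0$
everywhere and $\ms R>0$ at some point. The condition $\ms R>0$ is half
positive isotropic curvature.

\begin{proposition}\label{prop:dich}
If $M$ is self-dual with $s\ge0$ and is not of definite type, then $s\equiv0$
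and $M$ satisfies {\em(a)} of Theorem \ref{thm:main1}.
\end{proposition}

\begin{proof}
By assumption the space $V$ of parallel anti-self-dual 2-forms on $X$ is
non-zero, so $s\equiv0$. Since $V$ is closed under the cross product of
$\Lambda^-$, its dimension is one or three. If it is one, a subgroup of $\G$
of index at most two fixes a generator, and a multiple of this is a K\"ahler
form for the opposite orientation. If it is three, $X$ is hyperk\"ahler and so
Ricci-flat. By the Cheeger--Gromoll splitting theorem $X$ is then compact or
flat. In the first case $X$ is the required cover, and in the second a flat
torus is.
\end{proof}

\begin{lemma}\label{lemma:b}
If $M$ is of definite type, every finite cover $M'$ has $b_2^-(M')=0$.
If moreover $\G$ is finite, then $\G$ is trivial.
\end{lemma}

\begin{proof}
By \eqref{W} a harmonic anti-self-dual form on $M'$ is parallel, hence zero.
So $1-b_1(M')=(\chi-\tau)(M')/2$, which is multiplicative under finite covers.
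If $\G$ is finite, this number is $1$ for both $M$ and $X$.
\end{proof}

Until the end of Section \ref{s:fin} we assume that {\em $M$ is of definite
type}.

\subsection{Integrable solutions}
Let $T_t=e^{-t\Delta}$ be the heat semigroup on square-integrable
anti-self-dual 2-forms on the complete manifold $X$, and let $\Delta_0$ be the
Laplacian on functions. As $\ms R\ge0$, Kato's inequality gives the standard
pointwise domination $|T_t\omega|\le e^{-t\Delta_0}|\omega|$ (see \cite{Gu}).
In particular $T_t$ increases neither the $L^1$-norm nor the $L^\infty$-norm.

\begin{lemma}\label{lemma:contr}
There is $\theta<1$ such that $\|T_1f\|_1\le\theta\|f\|_1$ for all
$f\in L^1\cap L^2$.
\end{lemma}

\begin{proof}
Let $\theta\le1$ be the supremum of $\|T_1\omega\|_\infty$ over all
$\omega\in\Omega^-_c$ with $\|\omega\|_\infty\le1$. Since
$\langle T_1f,\omega\rangle=\langle f,T_1\omega\rangle$, the asserted inequality
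holds with this $\theta$.

Suppose $\theta=1$. Choose such forms $\omega_j$ and points $x_j$ with
$|T_1\omega_j|(x_j)\to1$. After applying deck transformations and passing to a
subsequence, we may assume $x_j\to x_\infty$. The solutions $T_t\omega_j$ of the
heat equation are bounded by $1$. By interior parabolic estimates a subsequence
converges smoothly on compact subsets of $(0,\infty)\times X$ to a solution
$\omega$, with $|\omega|\le1$ and $|\omega|(1,x_\infty)=1$. By \eqref{W},
\[
(\partial_t+\Delta_0)|\omega|^2=-2|\nabla\omega|^2-2(\ms R\omega,\omega)\le0 .
\]
The strong maximum principle gives $|\omega|\equiv1$ on $(0,1]\times X$.
The same identity then shows $\nabla\omega=0$ there. This is impossible, since
$M$ is of definite type.
\end{proof}

Let $\ms S$ be the space of smooth forms on $X$ whose covariant derivatives of
all orders $\ge 0$ lie in $L^1\cap L^\infty$. It is closed under $d$, $d^*$ and
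products. Since $X$ is complete, the integral of $d\beta$ vanishes for any
3-form $\beta\in\ms S$, as one sees by using cut-off functions with bounded
gradient. So we may integrate by parts freely in $\ms S$.

\begin{proposition}\label{prop:green}
There is a $\G$-equivariant linear map $\ms G$ from $\Omega^-_c$ to the
anti-self-dual forms in $\ms S$ such that $\Delta\ms Gf=f$.
\end{proposition}

\begin{proof}
By Lemma \ref{lemma:contr} we have
$\|T_tf\|_1\le\theta^{\lfloor t\rfloor}\|f\|_1$. Hence
$u=\ms Gf:=\int_0^\infty T_tf\,dt$ converges in $L^1$. For $\psi\in\Omega_c^-$,
\[
\langle u,\Delta\psi\rangle
=-\int_0^\infty\frac d{dt}\langle T_tf,\psi\rangle\,dt=\langle f,\psi\rangle .
\]
So $\Delta u=f$ and $u$ is smooth. For $x$ outside a compact set, $u$ is
harmonic on the unit ball $B(x)$ around $x$, and interior elliptic estimates give
\[
|\nabla^ku|(x)\le C_k\int_{B(x)}|u| .
\]
The constant does not depend on $x$, because $\G$ acts cocompactly by
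isometries. The right-hand side is bounded, and it is integrable in $x$ since
unit balls have bounded volume. Thus $u\in\ms S$.
\end{proof}

\subsection{A cocycle of linear growth}
The next proposition uses that the dimension is four.

\begin{proposition}\label{prop:Q}
There is a $\G$-equivariant linear map $Q$ from $\Omega^1_c$ to the 1-forms in
$\ms S$ which satisfies
\begin{enumerate}
\item[(i)] $d^*Q\eta=d^*\eta$ for all $\eta\in\Omega^1_c$,
\item[(ii)] $Qd^*\beta=0$ for all $\beta\in\Omega^2_c$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $u=\ms G(d^-\eta)$ and $Q\eta:=\eta-2d^*u$. Then (i) is clear.
By \eqref{W} we have $d^-Q\eta=d^-\eta-\Delta u=0$. So $dQ\eta$ is self-dual, and
\[
\|dQ\eta\|_2^2=\int_XdQ\eta\wedge dQ\eta=\int_Xd(Q\eta\wedge dQ\eta)=0 .
\]
Thus $Q\eta$ is closed. If $\eta=d^*\beta$, then $Q\eta=d^*(\beta-2u)$, and
therefore $\|Q\eta\|_2^2=\langle dQ\eta,\beta-2u\rangle=0$.
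\end{proof}

\begin{proposition}\label{prop:cocycle}
There are a map $b$ from $\G$ to the integrable 1-forms on $X$ and positive
constants $c,C$ such that, for all $g,h\in\G$,
\begin{align}\label{coc}
b(gh)=b(g)+g\,b(h),\qquad \|b(g)\|_1\ge c\,|g|-C .
\end{align}
\end{proposition}

\begin{proof}
Fix $o\in X$ and a smooth function $\varphi\ge0$ of integral one, supported in
the unit ball around $o$. The function $g\varphi-\varphi$ has integral zero.
Since integration identifies $H^4_c(X,\RR)$ with $\RR$, there is
$\eta_g\in\Omega^1_c$ with $d^*\eta_g=g\varphi-\varphi$. Since
$H^3_c(X,\RR)\simeq H_1(X,\RR)=0$, any two choices of $\eta_g$ differ by an
element of $d^*\Omega^2_c$. By Proposition \ref{prop:Q} (ii), the form
$b(g):=Q\eta_g$ does not depend on the choice. As $\eta_g+g\eta_h$ is a possible
choice for $\eta_{gh}$, we obtain the cocycle identity.

Put $R=\operatorname{dist}(o,go)$ and
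$f(x)=\max\{R-\operatorname{dist}(o,x),0\}$. This function is 1-Lipschitz and has
compact support. It is at least $R-1$ on the support of $\varphi$, and at most
$1$ on that of $g\varphi$. By Proposition \ref{prop:Q} (i),
\[
\|b(g)\|_1\ge-\langle b(g),df\rangle=\int_Xf\,(\varphi-g\varphi)\ge R-2 .
\]
The orbit map $\G\to X$ is a quasi-isometry, so this gives the inequality.
\end{proof}

\section{The fundamental group is virtually free}\label{s:vf}
Choose a measurable fundamental domain $D\subset X$ and a measurable orthonormal
coframe on it, and translate the coframe by $\G$. Put $Y=D\times\{1,2,3,4\}$.
Then the space of integrable 1-forms is identified, up to an equivalent norm,
with $L^1(\G\times Y)$, where $(gf)(h,y)=f(g^{-1}h,y)$.

\begin{lemma}\label{lemma:ends}
Let $b:\G\to L^1(\G\times Y)$ be a cocycle, and $H\subset\G$ a finitely generated
subgroup with one end. Then $\|b(g)\|/|g|\to0$ as $g\to\infty$ in $H$.
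\end{lemma}

\begin{proof}
For $y\in Y$ define a function on $\G$ by $u_y(h)=b(h^{-1})(1,y)$.
The cocycle identity shows that, for almost all $y$,
\[
u_y(g^{-1}h)-u_y(h)=\big(h^{-1}b(g)\big)(1,y)=b(g)(h,y).
\]
Put $A_{y,t}=\{h\in\G: u_y(h)>t\}$. Writing the absolute value of the left-hand
side as the length of an interval of values of $t$, and summing over $h$, we get
\begin{align}\label{coarea}
\|b(g)\|=\int_Y\int_\RR\#(A_{y,t}\sd gA_{y,t})\,dt\,dy ,
\end{align}
where $\sd$ is the symmetric difference. For $A\subset\G$ let $\delta(A)$ be the
sum of $\#(A\sd aA)$ over the generators $a$ of $\G$. Then
\begin{align}\label{dom}
\#(A\sd gA)\le|g|\,\delta(A).
\end{align}
By \eqref{coarea}, $\delta(A_{y,t})$ is integrable in $(y,t)$, and so it is finite
almost everywhere.

Let $A$ satisfy $\delta(A)<\infty$. We claim that $\#(A\sd gA)$ is bounded for
$g\in H$. Join $h$ to $ah$ for every $h\in\G$ and every $a$ in a finite generating
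set of $H$. The components of this graph are the cosets $Hx$, and each is a
Cayley graph of $H$. By \eqref{dom} only finitely many edges join $A$ to its
complement. So $A\cap Hx$ is empty or equal to $Hx$ for all but finitely many
cosets. For each remaining coset it is finite or cofinite in $Hx$, because $H$
has one end. Hence $A$ differs by a finite set from a union $A'$ of cosets, and
$\#(A\sd gA)\le2\,\#(A\sd A')$ for $g\in H$. This proves the claim.

Now divide \eqref{coarea} by $|g|$ and let $g\to\infty$ in $H$. The integrand
tends to zero almost everywhere by the claim, and it is dominated by
$\delta(A_{y,t})$ by \eqref{dom}. The lemma follows from the dominated
convergence theorem.
\end{proof}

\begin{proposition}\label{prop:vf}
The group $\G$ acts on a locally finite tree, without inversions, with finite
stabilizers and with finite quotient. In particular it has a free normal subgroup
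of finite index.
\end{proposition}

\begin{proof}
By \eqref{coc} and Lemma \ref{lemma:ends}, $\G$ has no finitely generated subgroup
with one end. Dunwoody's theorem \cite{Du} says that a finitely presented group is
the fundamental group of a finite graph of groups, whose edge groups are finite
and whose vertex groups are finitely generated with at most one end.
For $\G$ the vertex groups must therefore be finite. The Bass--Serre tree has the
stated properties, and the fundamental group of a finite graph of finite groups
is virtually free \cite[II.2.6]{Se}.
\end{proof}

\section{The intersection form}\label{s:form}
Put $L=H_2(X,\ZZ)=\pi_2(M)$. The intersection number $x\cdot y$ is a
$\G$-invariant integral symmetric form on $L$, and the equivariant intersection
form is $\sum_g(x\cdot gy)\,g$. A {\em unit vector} is an element $e$ with
$e\cdot e=1$. Fix a free normal subgroup $F\subset\G$ of finite index.

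\subsection{Diagonalization}
We use the following known results.
\begin{enumerate}
\item[(1)] For a closed oriented 4-manifold with free fundamental group $F$, the
module $\pi_2$ is finitely generated and free over $\ZZ F$, and the equivariant
intersection form is non-singular \cite{Hil}.
\item[(2)] Finitely generated projective $\ZZ F$-modules are free \cite{Ba}.
\item[(3)] If a closed oriented smooth 4-manifold has positive definite
intersection form, then $H_2$ modulo torsion has an orthonormal basis, whatever
the fundamental group is \cite{Do}.
\end{enumerate}
Let $N\subset F$ be a normal subgroup of finite index. Since $N$ is free, the
spectral sequence of the covering identifies $H_2(X/N,\ZZ)$ with the group $L_N$ of
coinvariants. The intersection form on it is
$\bar x\cdot\bar y=\sum_{\nu\in N}x\cdot\nu y$. By Lemma \ref{lemma:b} and (3),
$L_N$ has an orthonormal basis.

\begin{proposition}\label{prop:diag}
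The form on $L$ is positive definite, and the unit vectors, taken up to sign,
constitute an orthonormal $\ZZ$-basis of $L$.
\end{proposition}

\begin{proof}
By (1) choose a $\ZZ F$-basis $v_1,\dots,v_k$ of $L$. The elements $gv_i$, $g\in F$,
form a $\ZZ$-basis, and their images form a basis of $L_N$. The support of a vector
is the set of elements of $F$, or of $F/N$, at which it has a non-zero coordinate.
We give $F$ a word metric and $F/N$ the quotient metric.

There is an integer $r\ge1$ such that $gv_i\cdot hv_j=0$ whenever $g$ and $h$ are at
distance greater than $r$. If a vector has support in a ball of radius $\rho$, and
$N$ contains no non-trivial element of length at most $2\rho+r$, then
\begin{align}\label{lift}
\bar x\cdot\bar x=x\cdot x,\qquad\text{and $\bar x\ne0$ if $x\neq0$}.
\end{align}
Such an $N$ exists for every $\rho$, since $F$ is residually finite. So $L$ is
positive definite.

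By non-singularity, the Gram matrix of $L$ has an inverse with entries in $\ZZ F$.
Let $\kappa$ be the sum of the absolute values of all coefficients of this inverse.
Then the inverse of the Gram matrix of $L_N$ has operator norm at most $\kappa$, for
every $N$. As $L_N$ is positive definite, the sum of the squares of the coordinates
of $w\in L_N$ is at most $\kappa\,(w\cdot w)$.

Let $w\in L_N$ be a unit vector. Its support has at most $\kappa$ points. The
support cannot be divided into two non-empty parts at distance greater than $r$,
since $w$ would then be a sum of two orthogonal non-zero vectors. Hence the support
lies in a ball of radius $\kappa r$. This bound is independent of $N$. Choose $N$ as
in \eqref{lift} for $\rho=\kappa r$. Then every unit vector of $L_N$ lifts to a unit
vector of $L$.

Let $U\subset L$ be spanned by the unit vectors. By the Cauchy--Schwarz inequality
and integrality, two unit vectors are orthogonal or equal up to sign. Any $x\in L$
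pairs non-trivially with only finitely many of them, by Bessel's inequality.
Therefore $L=U\oplus U^\perp$ as $\ZZ F$-modules. We have shown that $U$ maps onto
$L_N$, so $(U^\perp)_N=0$. But $U^\perp$ is free by (2). Hence $U^\perp=0$.
\end{proof}

\subsection{The action on unit vectors}
\begin{proposition}\label{prop:free}
The group $\G$ acts freely on the set of pairs $\pm e$ of unit vectors.
Consequently $L$ is a free $\ZZ\G$-module of rank $b_2(M)$, with an orthonormal
basis for the equivariant intersection form.
\end{proposition}

\begin{proof}
The stabilizer of $\pm e$ in $F$ preserves the finite support of $e$, so it is
trivial. Hence the stabilizer in $\G$ is finite. Suppose that it contains an element
$g$ of prime order $p$.

Let $p=2$. Represent $e$ by an immersion $\iota:\Sigma\to X$ of a closed surface
whose projection to $X/\langle g\rangle$ is self-transverse. Then $e\cdot ge$ is a
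signed count of the pairs $(a,a')$ with $\iota(a)=g\iota(a')$. Exchanging $a$ and
$a'$ is an involution of this set, and it has no fixed point since $g$ acts freely.
So $e\cdot ge$ is even, which contradicts $ge=\pm e$.

Let $p$ be odd. Then $g$ acts freely on $M'=X/F$. By Lemma \ref{lemma:b} and the
multiplicativity of the signature, $b_2(M'/\langle g\rangle)=b_2(M')/p$.
On the other hand $g$ permutes an orthonormal basis of $H_2(M',\RR)$ up to sign, and
since $p$ is odd the basis can be chosen so that no signs occur. The dimension of
the invariant subspace is then the number of orbits. It exceeds $b_2(M')/p$, because
the image of $e$ is fixed. This is a contradiction.

So the action is free. The number of orbits is $b_2(M')/[\G:F]$, which equals
$b_2(M)$, again by multiplicativity of the signature.
\end{proof}

\begin{proposition}\label{prop:scob}
If $\G$ is free of rank $m$ and $n=b_2(M)$, then $M$ is topologically $s$-cobordant
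to $M_{m,n}$. If $m\le1$, it is homeomorphic to $M_{m,n}$.
\end{proposition}

\begin{proof}
By \cite[Theorem C]{HKT}, which applies to free groups, two closed oriented
4-manifolds with the same free fundamental group are $s$-cobordant if they have
isometric equivariant intersection forms, the same $w_2$-type and the same
Kirby--Siebenmann invariant. The forms of $M$ and $M_{m,n}$ are isometric by
Proposition \ref{prop:free}. Both manifolds are smooth. If $n>0$, neither universal
cover is spin. If $n=0$, both manifolds have $H^2(\,\cdot\,,\ZZ/2)=0$ and are spin.
This proves the first assertion. The second follows from the topological
$s$-cobordism theorem, which holds for the trivial group and for $\ZZ$ \cite{FQ}.
\end{proof}

\section{Finite subgroups of the fundamental group}\label{s:fin}
In this section $\G$ is infinite. Let $E$ be the space of ends of $X$. It is also the
space of ends of the tree in Proposition \ref{prop:vf}. For a non-trivial finite
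subgroup $G\subset\G$, let $E_G\subset E$ be the closed set of ends with non-trivial
stabilizer in $G$. We write $C(\,\cdot\,)$ for locally constant integer-valued
functions.

\subsection{Fixed ends}
\begin{lemma}\label{lemma:tate}
The set $E_G$ is non-empty, and
\begin{align}\label{tate}
\tH^i(G,\ZZ)\simeq\tH^{i+4}\big(G,C(E_G)/\ZZ\big)\quad\text{for all }i .
\end{align}
If $G$ has prime order, $E_G$ consists of two points.
\end{lemma}

\begin{proof}
The cellular chain complex of $X$ consists of free $\ZZ G$-modules. Its homology
groups in degrees $0,\dots,4$ are $\ZZ,0,L,H_3(X),0$, and $L$ is $\ZZ G$-free by
Proposition \ref{prop:free}. Dimension shifting through the modules of cycles and
boundaries gives $\tH^i(G,\ZZ)\simeq\tH^{i+4}(G,H_3(X))$. By Poincar\'e duality,
$H_3(X)\simeq H^1_c(X)\simeq C(E)/\ZZ$ equivariantly.

The group $G$ acts freely on the totally disconnected space $E\setminus E_G$, so there
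is an open and closed fundamental domain in it. Hence the compactly supported
functions on $E\setminus E_G$ form an induced module, whose Tate cohomology vanishes.
If $E_G\ne\emptyset$, this module is the kernel of the surjection
$C(E)/\ZZ\to C(E_G)/\ZZ$, and \eqref{tate} follows.

Suppose that $G$ has prime order $p$. If $E_G$ were empty, we would get
$\ZZ/p\simeq\tH^4(G,C(E)/\ZZ)\simeq\tH^5(G,\ZZ)=0$. So $E_G\neq\emptyset$, and the same
then holds for any $G$. For $G$ of order $p$ the action on $E_G$ is trivial, and
\eqref{tate} with $i=0$ reads $\ZZ/p\simeq(C(E_G)/\ZZ)\otimes\ZZ/p$. Thus $\#E_G=2$.
\end{proof}

\begin{proposition}\label{prop:two}
For every non-trivial finite subgroup $G\subset\G$, the set $E_G$ consists of two
ends, and $G$ fixes both. Moreover $H^4(G,\ZZ)\simeq\ZZ/\#G$, so $G$ has periodic
cohomology of period dividing four.
\end{proposition}

\begin{proof}
The second assertion follows from the first and \eqref{tate}. Let $G$ be a
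counterexample to the first, of least order. By Lemma \ref{lemma:tate} each subgroup
of prime order fixes exactly two ends, which we call its pair, and $E_G$ is the union
of these pairs. Put $P=C(E_G)/\ZZ$.

Suppose $\#E_G=2$. Then some element exchanges the two ends, and by minimality it
generates $G$. It acts on $P\simeq\ZZ$ by $-1$, so $\tH^4(G,P)=0$. This contradicts
\eqref{tate}.

So $\#E_G>2$. Then $G$ is not cyclic. Indeed, in a cyclic group a subgroup of odd prime
order preserves, and therefore fixes, the pair of any other subgroup of prime order,
and there is at most one subgroup of order two. By minimality, every $g\neq1$ in $G$
fixes exactly two ends. Counting the pairs $(g,x)$ with $g\ne1$ and $gx=x$, we obtain
\[
\sum_{x}\Big(1-\frac1{\#G_x}\Big)=2-\frac2{\#G},
\]
where $x$ runs over representatives of the orbits in $E_G$. Each term lies in
$[1/2,1)$, so there are two or three orbits. Two orbits would force $G_x=G$ for both,
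and so $\#E_G=2$. Hence there are three, and one of the stabilizers has order two.

It follows that $G$ contains two involutions with different pairs. For $\#G>4$ this is
because the orbit just found has more than two points. For $\#G=4$ it is because $G$
is not cyclic and $\#E_G>2$. By minimality these involutions generate $G$, which is
thus dihedral. Let $K$ be a subgroup of prime order $p$ in its rotation subgroup, with
pair $\{x,y\}$. As $K$ is normal, $G$ preserves this pair. One of the two involutions,
say $t$, has a different pair, and so exchanges $x$ and $y$. By minimality again,
$G=\langle K,t\rangle$ is dihedral of order $2p$.

Let $p$ be odd. The $p$-primary part of $\tH^4(G,P)$ is the $t$-invariant part of
$\tH^4(K,P)$. Since $K$ acts freely on $E_G\setminus\{x,y\}$, we may replace $P$ in
the latter group by $C(\{x,y\})/\ZZ\simeq\ZZ$, on which $t$ acts by $-1$. Inversion of
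$K$ acts trivially on $H^4(K,\ZZ)$. So the invariant part is zero, whereas by
\eqref{tate} it is $\ZZ/p$.

Let $p=2$, so that $G\simeq(\ZZ/2)^2$. No end is fixed by $G$, since $t$ exchanges the
fixed ends of $K$. So $E_G$ consists of three orbits with stabilizers of order two,
and $H^6(G,C(E_G))\simeq(\ZZ/2)^3$. By \eqref{tate}, $\tH^5(G,P)\simeq\tH^1(G,\ZZ)=0$.
Hence $H^6(G,\ZZ)\simeq(\ZZ/2)^4$ injects into $(\ZZ/2)^3$, which is absurd.
\end{proof}

\subsection{Decomposition as a free product}
\begin{proposition}\label{prop:prod}
The group $\G$ is a free product of $b_1(M)$ groups of the form $G\rtimes\ZZ$ with
$G$ finite.
\end{proposition}

\begin{proof}
Let $T$ be the tree of Proposition \ref{prop:vf}, and $T'$ the subgraph of vertices and
edges with non-trivial stabilizer. By Proposition \ref{prop:two} each such stabilizer
determines a pair of ends. An edge and its two vertices determine the same pair, so
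the pair is constant on each component $T_0$ of $T'$. The fixed set of a vertex
stabilizer is a subtree having both ends of the pair as ends. Therefore $T_0$ contains
the line $\ell$ which joins them.

The stabilizer $\G_0$ of $T_0$ acts on $T_0$ with finite quotient, so it is infinite.
It preserves $\ell$ and acts on it with finite kernel $G$. An element reversing $\ell$
would fix a vertex of $\ell$, as there are no inversions. It would then fix both ends
of $\ell$ by Proposition \ref{prop:two}, which is impossible. So $\G_0$ acts on $\ell$
by translations, and $\G_0\simeq G\rtimes\ZZ$.

Collapse each component of $T'$ to a point. We obtain a tree on which $\G$ acts with
finite quotient and trivial edge stabilizers. So $\G$ is a free product of finitely
many groups $\G_0$ as above and finitely many copies of $\ZZ$ \cite[I.5.4]{Se}. Each
factor has first Betti number one, so there are $b_1(M)$ factors.
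\end{proof}

\section{Summary, and a version in all dimensions}\label{s:summary}
\subsection{Proof of the main theorems}
The preceding sections give the following.

\begin{theorem}\label{thm:def}
If $M$ is of definite type, for instance if $s/3-2W^->0$, then $M$ satisfies {\em(b)}
of Theorem \ref{thm:main1} and {\em(i)--(iv)} of Theorem \ref{thm:main2}.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:vf} a finite cover has free fundamental group, and
Proposition \ref{prop:scob} applied to it gives (b). If $\G$ is finite, it is trivial
by Lemma \ref{lemma:b} and (i) holds with $m=0$. Otherwise (i) follows from
Propositions \ref{prop:two} and \ref{prop:prod}. Assertion (ii) is Proposition
\ref{prop:free}. By (i), $\G$ is free if it is torsion-free, is trivial if $m=0$, and
contains $\ZZ$ with finite index if $m=1$. So (iii) and (iv) follow from Proposition
\ref{prop:scob}.
\end{proof}

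\begin{proof}[Proof of Theorems \ref{thm:main1} and \ref{thm:main2}]
Let $M$ be self-dual with $s\ge0$. If it is of definite type, Theorem \ref{thm:def}
applies. If not, then $s\equiv0$ and (a) holds by Proposition \ref{prop:dich}.
Finally, (a) and (b) exclude each other. A cover as in (a) has $b_2^->0$, and so have
its finite covers. On the other hand every finite cover of $M_{m,n}$ is again of the
form $M_{m',n'}$ and has $b_2^-=0$.
\end{proof}

These theorems say nothing about the smooth structure, even for $m=0$.
For $m\ge2$ we do not obtain a homeomorphism, because the $s$-cobordism theorem
of \cite{FQ} does not cover non-abelian free groups.

\subsection{Other dimensions}
If the curvature assumption is made on all 2-forms, the argument of Sections
\ref{s:lap} and \ref{s:vf} is independent of the dimension.

\begin{theorem}\label{thm:high}
Let $M$ be a compact connected Riemannian manifold without boundary, of any dimension.
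Suppose that the curvature term $\Delta-\nabla^*\nabla$ on 2-forms is non-negative,
and that the universal cover has no non-zero parallel 2-form. Then $\pi_1(M)$ is
virtually free.
\end{theorem}

\begin{proof}
Lemma \ref{lemma:contr} and Proposition \ref{prop:green} hold for $\Lambda^2$ with the
same proofs. For $\eta\in\Omega^1_c$ put $u=\ms G(d\eta)$ and $Q\eta=\eta-d^*u$.
Since $\Delta du=d\Delta u=0$, we have
$\|d^*du\|_2^2=\langle\Delta du,du\rangle=0$, and then
$\|du\|_2^2=\langle u,d^*du\rangle=0$. Therefore $dd^*u=\Delta u=d\eta$, and $Q\eta$ is
closed. Properties (i) and (ii) of Proposition \ref{prop:Q} follow as before.
The proofs of Propositions \ref{prop:cocycle} and \ref{prop:vf} need only the obvious
changes of degrees.
\end{proof}

In even dimensions, positive isotropic curvature implies that this curvature term is
positive \cite{MW}. So such manifolds have virtually free fundamental group, as
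conjectured by Gromov \cite{Gr}. In dimension four and in high dimensions the Ricci
flow gives much more precise results on them; see \cite{CTZ,Br}.

\end{document}
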